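\documentclass[a4paper,10pt]{amsart}

\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{corollary}[defn]{Corollary}
\newtheorem{conjecture}[defn]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

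\title[The AMU conjecture deep in the Torelli group]{The Andersen--Masbaum--Ueno conjecture\\ deep in the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Andersen--Masbaum--Ueno conjecture for an entire term of the lower central series of the Torelli group of a closed surface. Every non-trivial element of this normal subgroup has infinite order in the quantum representations at all sufficiently large levels. The result holds for every compact, simply connected, simple gauge group. For $SU(2)$ and genus $g$ one can take the term of index $72g$. We show that such a mapping class has two distinct quantum eigenvalues which are too close to each other for their ratio to be a root of unity. They are produced by the action of the mapping class on a deformation quantization of the moduli space, near the trivial connection.
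\end{abstract}

\maketitle

\section{Introduction}\label{section: intro}

\subsection{Quantum representations and the Hitchin connection}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\Gamma$, and let $G$ be a compact, simply connected, simple Lie group. Witten's quantum Chern--Simons theory \cite{Wit} assigns to each level $k$ a finite dimensional Hilbert space $V_k$ and a projective representation
\[
\rho_k\colon \Gamma\to PU(V_k).
\]
Reshetikhin and Turaev constructed these \emph{quantum representations} from quantum groups \cite{RT,Tur}. Geometrically, $V_k$ is the quantization of the moduli space of flat $G$-connections on $\Sigma$, and $\rho_k$ is the monodromy of the projectively flat connection of Hitchin \cite{Hit} and of Axelrod, Della Pietra and Witten \cite{ADW}. For $G=SU(n)$ the two descriptions agree, by work of Laszlo \cite{Las} and of Andersen and Ueno \cite{AU}.

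The large level behaviour of $\rho_k$ is governed by deformation quantization. Andersen used Toeplitz operators to prove asymptotic faithfulness for $SU(n)$ \cite{And06}, and skein-theoretic proofs for $SU(2)$ are given in \cite{FWW,MN}. He then encoded the expansion of the Hitchin connection to all orders in a \emph{formal Hitchin connection} \cite{And12}. Andersen, Masulli and Sch\"atz developed the general theory of such formal connections \cite{AMS}. A flat, equivariant formal connection makes $\Gamma$ act by automorphisms of a star product. In this paper we use an action of this kind to obtain information on the individual eigenvalues of $\rho_k$.

\subsection{The conjecture of Andersen, Masbaum and Ueno}

Products of commuting Dehn twists have finite order in every $\rho_k$. The following conjecture from \cite{AMU} predicts that, up to taking powers, these are the only such classes.

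\begin{conjecture}\label{conj: AMU}
If $\phi\in\Gamma$ has a pseudo-Anosov piece, then $\rho_k(\phi)$ has infinite order for all sufficiently large $k$.
\end{conjecture}

The conjecture is also stated for surfaces with boundary. It was proved for the four-holed sphere in \cite{AMU} and for the one-holed torus by Santharoubane \cite{San}. Egsgaard and J\o rgensen treated homological pseudo-Anosov classes of punctured spheres \cite{EJ}, and March\'e and Santharoubane treated certain point-pushing classes \cite{MS}. Detcherry and Kalfagianni showed that the $SO(3)$ version follows from exponential growth of the Turaev--Viro invariants of the mapping torus \cite{DK}, which yields families of examples in higher genus, see \cite{DK,BDKY}.

The closest result to ours is due to Detcherry \cite{Det}. He proved that the pseudo-Anosov classes in the derived subgroup of the Johnson kernel have infinite order in the $SO(3)$ representations at all large \emph{prime} levels.

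\subsection{The lower central series of the Torelli group}

Let $\I\subset\Gamma$ be the Torelli group, and put $\I_1=\I$ and $\I_{j+1}=[\I,\I_j]$. Each $\I_j$ is an infinite normal subgroup of $\Gamma$, and therefore contains pseudo-Anosov classes \cite{Iva}.

Let $\g$ be the complexified Lie algebra of $G$. We set
\[
d=(g-1)\dim G,
\]
and we let $W$ be an integer such that the algebra of invariant polynomials $\C[\g^{\oplus 2g}]^G$ is generated in degrees at most $W$. For $G=SU(2)$ one can take $W=3$. Our main result is the following.

\begin{thm}\label{thm: main}
Let $j\geq W(8d+5)+1$ and let $\phi\in\I_j$ be non-trivial. Then $\rho_k(\phi)$ has infinite order for all sufficiently large $k$. For $G=SU(2)$ this applies to every $j\geq 72g-56$.
\end{thm}

Thus Conjecture \ref{conj: AMU} holds on $\I_j$ exactly as stated, with no arithmetic condition on the level, and for every gauge group. To our knowledge this is the first infinite normal subgroup of the mapping class group of a closed surface for which this is known. The theorem also applies to subgroups which are not assumed to lie deep in $\I$.

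\begin{corollary}\label{cor: subgroups}
Let $K\subset\Gamma$ be a subgroup such that $K\cap\I$ is not virtually abelian. Then some element of $K$ has infinite order in $\rho_k$ for all sufficiently large $k$.
\end{corollary}

We do not prove Conjecture \ref{conj: AMU} for arbitrary pseudo-Anosov classes. Our depth $j$ grows with the genus, whereas the depth in \cite{Det} does not, so we do not recover the result of that paper at prime levels.

\subsection{Small gaps in the quantum spectrum}

Theorem \ref{thm: main} is deduced from an analytic statement.

\begin{thm}\label{thm: gaps intro}
Let $m\geq1$, let $j\geq Wm+1$, and let $\phi\in\I_j$ be non-trivial. For every $\theta<m/4$ and all sufficiently large $k$, a unitary operator representing $\rho_k(\phi)$ has two eigenvalues $\lambda,\lambda'$ with
\[
0<|\lambda-\lambda'|<k^{-\theta}.
\]
\end{thm}

The ratio $\lambda/\lambda'$ is an algebraic number whose degree is polynomially bounded in $k$. If $\theta$ is large, it is too close to $1$ to be a root of unity.

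The trivial connection is a singular point of the moduli space, so in place of the star products of \cite{AMS} we work with the skein algebra. An element of $\I_j$ acts trivially on a high order neighbourhood of the trivial connection in this algebra. Filtrations of this type, and their relation to the Torelli group, were studied for the Kauffman bracket by Tsuji \cite{Tsu}. It follows that an operator concentrated near the trivial connection almost commutes with $\rho_k(\phi)$. If there were no small gaps, it would commute with $\rho_k(\phi)$ up to an error of much higher order. We exclude this by evaluating it on a Heegaard splitting of $S^3$, where the answer is a non-zero rational function of the quantum parameter.

Section \ref{section: skein} reviews the skein quantization, Section \ref{section: Torelli} treats the action of the Torelli group, and Section \ref{section: gaps} contains the estimates.

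\section{Skein quantization}\label{section: skein}

The first three subsections recall standard material. We refer to \cite{Tur,BK} for the modular categories and their TQFTs, to \cite{Kir,Wen} for unitarity, and to \cite{BFK} for skein algebras and their classical limits. For $G=SU(2)$ one can use the Kauffman bracket model of \cite{BHMV} throughout.

\subsection{The quantum representations}

Let $t$ be a root of the quantum group parameter, chosen so that the braidings and twists are defined over $\Q(t)$. The unitary modular category at level $k$ is obtained at
\[
t_k=\exp\Big(\frac{2\pi i}{\ell(k+h^\vee)}\Big),
\]
where $h^\vee$ is the dual Coxeter number and $\ell$ is a positive integer depending only on $G$. We need two facts about the representations.
\begin{enumerate}
\item[(R1)] By the Verlinde formula, $\dim V_k=O(k^d)$.
\item[(R2)] In a suitable basis of $V_k$, every $\rho_k(\phi)$ is represented by a matrix with entries in $\Q(t_k)$.
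\end{enumerate}

\subsection{The skein algebra}

Let $\Lambda\subset\C(t)$ be the ring of rational functions regular at $t=1$, and put $h=t-1$. We consider ribbon graphs whose edges are coloured by Weyl modules over $\Lambda$ and whose coupons are $\Lambda$-linear intertwiners. The \emph{skein module} of an oriented $3$-manifold is the $\Lambda$-module spanned by such graphs, modulo the relations given by Reshetikhin--Turaev evaluation in a ball.

Tensor products of Weyl modules over $\Lambda$ are direct sums of Weyl modules. Hence the skein module $\Sk(H)$ of a handlebody $H$ has a basis of spin networks carried by a trivalent spine. By the Peter--Weyl theorem,
\begin{equation}\label{eq: classical limit}
\Sk(H)/h\Sk(H)=\C[\Hom(\pi_1H,G_\C)]^G .
\end{equation}
A knot coloured by a module $E$ corresponds to the character of $E$ evaluated on the holonomy.

Let $\Sigma^\circ$ be the complement of an open disc in $\Sigma$, with mapping class group $\Gamma^\circ$. The \emph{skein algebra} $\Sk$ is the skein module of the handlebody $\Sigma^\circ\times[0,1]$, with the product given by stacking. Its classical limit is the finitely generated commutative algebra
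\[
\calO=\Sk/h\Sk=\C[\Hom(\pi_1\Sigma^\circ,G_\C)]^G\cong\C[G_\C^{2g}]^G .
\]
In particular
\begin{equation}\label{eq: commutator}
[\Sk,\Sk]\subset h\Sk .
\end{equation}
The group $\Gamma^\circ$ acts on $\Sk$ by $\Lambda$-algebra automorphisms, which lift its action on $\calO$. There is also an antilinear anti-involution $u\mapsto u^*$ with $t^*=t^{-1}$. It reflects the interval, reverses the edges and replaces the coupons by their adjoints. On $\calO$ it is complex conjugation of functions on $G^{2g}$.

Suppose that $S^3=H\cup_\Sigma H'$ is a Heegaard splitting. Then $\Sk(H)$ is a left $\Sk$-module and $\Sk(H')$ is a right $\Sk$-module. Modulo $h$, both actions are given by restricting a function and multiplying by it. Evaluation in $S^3$ defines a pairing
\[
\langle\cdot,\cdot\rangle\colon \Sk(H')\times\Sk(H)\to\Lambda .
\]

\subsection{Operators and vectors}

A given skein involves finitely many colours and rational functions, so it can be specialized to $t=t_k$ for all large $k$. The same is true of a given relation between skeins. All statements involving $k$ are understood for $k$ sufficiently large.

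The TQFT associates an operator $T_k(u)\in\End(V_k)$ to $u\in\Sk$, a vector $v_k(y)\in V_k$ to $y\in\Sk(H)$, and a functional $w_k(y')\in V_k^*$ to $y'\in\Sk(H')$. We normalize the latter two so that the empty graph has norm one. The following properties hold.
\begin{enumerate}
\item[(T1)] The map $T_k$ is a $*$-homomorphism, and $v_k$ and $w_k$ are module maps. If $U$ represents $\rho_k(\phi)$, with $\phi\in\Gamma^\circ$, then $UT_k(u)U^{-1}=T_k(\phi u)$.
\item[(T2)] For fixed $u,y,y'$, the norms of $T_k(u)$, $v_k(y)$ and $w_k(y')$ are bounded independently of $k$.
\item[(T3)] We have $w_k(y')\big(v_k(y)\big)=\kappa_k\,\langle y',y\rangle(t_k)$, where $|\kappa_k|^{-1}=O(k^{g\dim G/2})$.
\end{enumerate}
To see (T2), cut a graph in $\Sigma^\circ\times[0,1]$ along level surfaces into elementary pieces. A motion of marked points acts unitarily. A cup, cap or coupon has bounded norm, since its norm converges as $t_k\to1$. Every graph in $H$ or $H'$ can be pushed into a collar of $\Sigma^\circ$, which gives the other two bounds. In (T3), $|\kappa_k|^{-1}$ is the $g$-th power of the square root of the global dimension of the category.

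\subsection{A non-vanishing pairing}

\begin{prop}\label{prop: pairing}
Let $\phi\in\Gamma^\circ$ have image of infinite order in $\Gamma$. Then there are a Heegaard splitting $S^3=H\cup_\Sigma H'$ and elements $a\in\Sk$, $y\in\Sk(H)$, $y'\in\Sk(H')$ such that
\[
\langle y',(\phi a-a)y\rangle\neq0 .
\]
\end{prop}

\begin{proof}
The elements of $\Gamma$ which extend over every handlebody bounded by $\Sigma$ form a normal subgroup. If this subgroup were infinite, it would contain a pseudo-Anosov class \cite{Iva}. The attracting laminations of the conjugates of that class are dense in the space of projective measured laminations. They would all be limits of meridians of one fixed handlebody. This is impossible, since such limits form a nowhere dense set by Masur's theorem \cite{Mas}.

Hence $\phi$ does not extend over some handlebody $H$. So there is a meridian $\gamma\subset\Sigma^\circ$ of $H$ such that $\phi\gamma$ is not a meridian. By Dehn's lemma, $\phi\gamma$ is non-trivial in $\pi_1H$. We embed $H$ in $S^3$ in the standard way and call the complement $H'$.

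Let $a$ be the curve $\gamma$ coloured by a non-trivial simple module $E$. Let $y$ be the empty graph, and put $z=(\phi a-a)y$. Under \eqref{eq: classical limit}, $z$ becomes the function
\[
\alpha\mapsto \chi_E(\alpha(\phi\gamma))-\dim E .
\]
It does not vanish at an embedding $\alpha$ of the free group $\pi_1H$ into $G$, because the kernel of $E$ is finite. Thus $z$ has a non-zero coefficient in the basis of spin networks. Any finite set of basis elements is linearly independent in $V_k$ for large $k$. We may therefore fix $k$ with $v_k(z)\neq0$.

The space $V_k^*$ is spanned by spin networks in $H'$ coloured in the level $k$ category, so one of them pairs non-trivially with $v_k(z)$. Its coupons are represented by morphisms between tensor products of Weyl modules with highest weights in the alcove. These modules are tilting \cite{HHA}, so the morphisms lift to the local ring of $\C[t]$ at $t_k$. The evaluation in $S^3$ of $z$ together with the lifted network is a rational function which is non-zero at $t_k$. After multiplying the lifted coupons by powers of $h$, we obtain the required $y'\in\Sk(H')$.
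\end{proof}

\section{The Torelli group near the trivial connection}\label{section: Torelli}

\subsection{A filtration of the skein algebra}

Let $\m\subset\calO$ be the maximal ideal of the trivial representation, and let $I\subset\Sk$ be its preimage.

\begin{defn}
For $l\geq0$ we define
\[
F^l=\sum_{4i+j\geq l}h^iI^j\subset\Sk ,
\]
where $I^0=\Sk$. We say that $\phi\in\Gamma^\circ$ has \emph{depth at least $m$} if it acts trivially on $\Sk/F^{m+1}$.
\end{defn}

The $F^l$ are $\Gamma^\circ$-invariant two-sided ideals, with $F^1=I$ and $F^lF^{l'}\subset F^{l+l'}$. The operator $\Delta=\phi-1$ satisfies
\begin{equation}\label{eq: Leibniz}
\Delta(uu')=\Delta(u)\,\phi(u')+u\,\Delta(u').
\end{equation}
If $\phi$ has depth at least $m$, this gives
\begin{equation}\label{eq: shift}
\Delta F^l\subset F^{l+m}\qquad\text{for all } l\geq0 .
\end{equation}

\subsection{The depth of the lower central series}

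Let $\mathfrak n\subset\C[G_\C^{2g}]$ be the maximal ideal of the identity, and put $\m_l=\mathfrak n^l\cap\calO$. Then $\m_1=\m$. As $G_\C$ is reductive, the associated graded algebra of this filtration is $\C[\g^{\oplus2g}]^G$.

\begin{lemma}\label{lemma: invariants}
The ideal $\m_{W+1}$ is contained in $\mathfrak b=\sum_{i=1}^W\m_i\,\m_{W+1-i}$.
\end{lemma}

\begin{proof}
By the choice of $W$, we have $\m_l\subset\mathfrak b+\m_{l+1}$ for every $l\geq W+1$. Since $\mathfrak b$ contains $\mathfrak c=\m^{W+1}$, it suffices to show that $\m_l\subset\mathfrak c$ for large $l$.

Let $\tilde{\mathfrak c}$ be the ideal generated by $\mathfrak c$ in $\C[G_\C^{2g}]$. Its associated primes define closed invariant subsets of the fibre of the quotient map over the trivial character. Each of them contains the identity, which is the only closed orbit in that fibre. Krull's theorem therefore gives $\bigcap_l(\tilde{\mathfrak c}+\mathfrak n^l)=\tilde{\mathfrak c}$. Since $\tilde{\mathfrak c}\cap\calO=\mathfrak c$, we get $\bigcap_l(\mathfrak c+\m_l)=\mathfrak c$. As $\calO/\mathfrak c$ is finite dimensional, the claim follows.
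\end{proof}

\begin{prop}\label{prop: depth}
If $j\geq Wm+1$, then every element of $\I_j$ has a lift to $\Gamma^\circ$ of depth at least $m$.
\end{prop}

\begin{proof}
The Torelli group $\I^\circ\subset\Gamma^\circ$ maps onto $\I$, and hence $\I^\circ_j$ maps onto $\I_j$. We show that the elements of $\I_j^\circ$ have depth at least $m$.

We use an auxiliary filtration. Give weight $0$ to any element of $\Sk$, weight $i$ to any lift of an element of $\m_i$ for $1\leq i\leq W$, and weight $W+1$ to $h$. Let $\tilde F^l$ be spanned by the products of such factors with total weight at least $l$.

An element $\psi\in\I^\circ$ acts on $G_\C^{2g}$ by a map which fixes the identity and whose derivative there is the identity. Hence $(\psi-1)\m_i\subset\m_{i+1}$, and $(\psi-1)\calO\subset\m_1$. So $\psi-1$ raises the weight of each factor by at least one. For a factor of weight $W$ this uses Lemma \ref{lemma: invariants} and the weight of $h$. By \eqref{eq: Leibniz}, we get $(\psi-1)\tilde F^l\subset\tilde F^{l+1}$ for all $l$.

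Taking commutators, we find $(\phi-1)\tilde F^l\subset\tilde F^{l+j}$ for $\phi\in\I^\circ_j$. Comparing the weights of the factors shows that $\tilde F^{Wm+1}\subset F^{m+1}$. Thus $(\phi-1)\Sk\subset F^{m+1}$.
\end{proof}

\section{Small gaps and infinite order}\label{section: gaps}

\begin{thm}\label{thm: gaps}
Let $\phi\in\Gamma^\circ$ have depth at least $m\geq1$, and assume that its image in $\Gamma$ has infinite order. Let $0\leq\theta<m/4$. Then, for all sufficiently large $k$, a unitary operator $U_k$ representing $\rho_k(\phi)$ has two eigenvalues with $0<|\lambda-\lambda'|<k^{-\theta}$.
\end{thm}

The proof occupies the three subsections below. We first derive the statements of the introduction. The Torelli group is torsion free, so Theorem \ref{thm: gaps intro} follows from Theorem \ref{thm: gaps} and Proposition \ref{prop: depth}.

\begin{proof}[Proof of Theorem \ref{thm: main}]
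Apply Theorem \ref{thm: gaps intro} with $m=8d+5$ and $\theta=2d+\frac65$. For all large $k$, the operator $\Ad U_k$ on $\End(V_k)$ has an eigenvalue $\omega=\lambda/\lambda'$ with
\[
0<|\omega-1|<k^{-2d-6/5}.
\]
By (R2), $\Ad U_k$ is defined over $\Q(t_k)$. By (R1), the degree of $\omega$ over $\Q$ is therefore at most
\[
(\dim V_k)^2\,[\Q(t_k):\Q]=O(k^{2d+1}).
\]
Suppose that $\omega$ is a root of unity of order $\nu$. Its degree is the Euler function of $\nu$, which is at least $c_\delta\nu^{1-\delta}$ for every $\delta>0$. Hence $\nu=O(k^{2d+11/10})$. On the other hand $|\omega-1|\geq4/\nu$. For large $k$ these inequalities are incompatible. So $\omega$ is not a root of unity, and $\rho_k(\phi)$ has infinite order.

For $G=SU(2)$ we have $d=3g-3$ and $W=3$, so that $W(8d+5)+1=72g-56$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: subgroups}]
By the Tits alternative for mapping class groups \cite{Iva,McC}, the group $K\cap\I$ contains a non-abelian free group. The $j$-th term of the lower central series of this free group is non-trivial and lies in $\I_j$. Now apply Theorem \ref{thm: main}.
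\end{proof}

\subsection{A calculus near the trivial connection}

We fix $\phi$ as in Theorem \ref{thm: gaps}, and a Heegaard splitting as in Proposition \ref{prop: pairing}.

Let $J\subset\calO$ be the ideal of functions vanishing on $\Hom(\pi_1H,G_\C)$, and define $J'$ in the same way using $H'$. With generators of $\pi_1\Sigma^\circ$ adapted to the splitting, these subvarieties are $\{1\}\times G_\C^g$ and $G_\C^g\times\{1\}$. Their ideals in $\C[G_\C^{2g}]$ have sum $\mathfrak n$. Taking invariants is exact, so $J+J'=\m$.

Both $J$ and $J'$ are stable under $*$. We can therefore choose $x_1,\dots,x_p\in\Sk$ with $x_i^*=x_i$, whose classical limits generate $\m$ and lie each in $J$ or in $J'$. Then
\begin{equation}\label{eq: generators}
I=h\Sk+\sum_i\Sk x_i ,
\end{equation}
and for each $i$ we have
\begin{equation}\label{eq: two kinds}
x_i\,\Sk(H)\subset h\,\Sk(H)\qquad\text{or}\qquad \Sk(H')\,x_i\subset h\,\Sk(H').
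\end{equation}

From now on we write $u$ for the sequence of operators $T_k(u)$, and we drop the index $k$ from $U_k$, $v_k$ and $w_k$. Implied constants may depend on everything except $k$. We put
\[
\epsilon=k^{-1/4},\qquad \xi_i=\epsilon^{-1}x_i,\qquad N=\sum_ix_i^2,\qquad R=(1+\epsilon^{-2}N)^{-1}.
\]
Thus $h=O(\epsilon^4)$, $N\in F^2$ and $0<R\leq1$. Since $\xi_i^2\leq R^{-1}$, we also have
\begin{equation}\label{eq: xi R}
\|\xi_iR\|\leq1 .
\end{equation}

Let $\B$ be the algebra of sequences of operators generated by the elements of $\Sk$, by $R$, and by bounded sequences of scalars. By (T2), its elements are bounded. From \eqref{eq: commutator} we get
\[
[\xi_i,u]\in\epsilon^3\B\quad(u\in\Sk),\qquad [\xi_i,R]=-\epsilon^{-3}R\,[x_i,N]\,R\in\epsilon R\B ,
\]
and therefore
\begin{equation}\label{eq: commutation}
[\xi_i,\xi_j]\in\epsilon^2\B,\qquad [\xi_i,\B]\subset\epsilon\B,\qquad [\xi_i,R\B]\subset\epsilon R\B .
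\end{equation}

We introduce Sobolev norms on $V_k$, in analogy with those of the harmonic oscillator \cite{Shu}. For $n\geq0$ let
\[
\|\psi\|_n^2=\sum_{|\alpha|\leq n}\|\xi^\alpha\psi\|^2 ,
\]
where $\xi^\alpha$ runs through the words of length at most $n$ in the $\xi_i$. Let $\|\cdot\|_{-n}$ be the dual norm. These norms increase with $n\in\Z$.

\begin{defn}
A sequence of operators $A$ has \emph{order $r\in\Z$} if, for every $n\in\Z$, there is a constant $C_n$ such that $\|A\psi\|_n\leq C_n\|\psi\|_{n+r}$ for all large $k$ and all $\psi\in V_k$.
\end{defn}

Orders add under composition. A sequence of order $r\leq0$ is bounded in operator norm.

\begin{lemma}\label{lemma: orders}
\leavevmode
\begin{enumerate}
\item If $u\in F^l$, then $\epsilon^{-l}u$ has order $l$.
\item The operators $U^{\pm1}$ have order $0$.
\item For each $i\in\Z$, the operator $R_i=U^iRU^{-i}$ has order $-1$.
\end{enumerate}
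\end{lemma}

\begin{proof}
For sequences of order $0$ or $\pm1$, it suffices to prove the estimates between norms of non-negative index, both for the sequence and for its adjoint. The remaining estimates follow by duality.

(1) By definition, the self-adjoint operator $\xi_i$ has order $1$. For $u\in\Sk$, relation \eqref{eq: commutation} lets us write $\xi^\alpha u=\sum B_\beta\xi^\beta$, with $B_\beta\in\B$ and $|\beta|\leq|\alpha|$. The same holds for $u^*$, so $u$ has order $0$. By \eqref{eq: generators}, an element of $F^l$ is a sum of products of elements of $\Sk$, of $e$ factors $h$, and of $f\leq l$ factors $x_i$, with $4e+f\geq l$. This gives (1).

(2) We have $\|\xi^\alpha U\psi\|=\|(U^{-1}\xi U)^\alpha\psi\|$. Each $U^{-1}\xi_iU=\epsilon^{-1}\phi^{-1}(x_i)$ has order $1$ by (1). The same argument applies to $U^{-1}=U^*$.

(3) By \eqref{eq: commutation}, we can write $\xi^\alpha R=\sum RB_\beta\xi^\beta$, with $B_\beta\in\B$ and $|\beta|\leq|\alpha|$. Together with \eqref{eq: xi R}, this gives $\|R\psi\|_{n+1}\leq C_n\|\psi\|_n$ for $n\geq0$. As $R$ is self-adjoint, it has order $-1$. The claim for $R_i$ follows from (2).
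\end{proof}

\subsection{Two estimates}

We extend $\Delta$ to all operators by $\Delta A=UAU^{-1}-A$. By (T1), this agrees with the earlier definition on $\Sk$. The Leibniz rule \eqref{eq: Leibniz} remains valid, with $\phi(A)=UAU^{-1}$.

The first estimate says that operators concentrated near the trivial connection are almost invariant.

\begin{lemma}\label{lemma: differences}
Let $s\geq1$, $L\geq s(m+1)$ and $u\in\Sk$. Then
\[
\|\Delta^s(R^Lu)\|=O(\epsilon^{sm}).
\]
\end{lemma}

\begin{proof}
The resolvent identity gives
\[
\Delta R_i=-\epsilon^{-2}\,R_{i+1}\,\phi^i(\Delta N)\,R_i ,
\]
and $\phi^i(\Delta N)\in F^{2+m}$ by \eqref{eq: shift}. We claim that $\Delta^s(R^Lu)$ is a finite sum of terms $\pm\epsilon^{-2e}X$ with $0\leq e\leq s$. Here $X$ is a product, in some order, of $L+e$ operators $R_i$ and of elements $u_1\in F^{l_1},\dots,u_q\in F^{l_q}$, where
\[
l_1+\dots+l_q=2e+sm .
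\]
This follows by induction on $s$ from the Leibniz rule. If $\Delta$ falls on some $u_i$, it raises $l_i$ by $m$. If it falls on a resolvent, it raises $e$ by one and inserts an element of $F^{2+m}$. Conjugating the other factors by $U$ changes none of these numbers.

By Lemma \ref{lemma: orders}, each term is $\epsilon^{sm}$ times a sequence of order
\[
(2e+sm)-(L+e)\leq s(m+1)-L\leq0 . \qedhere
\]
\end{proof}

The second estimate expresses that the two handlebodies have only the trivial connection in common.

\begin{lemma}\label{lemma: localization}
Let $B_0,\dots,B_l\in\B$, $y\in\Sk(H)$ and $y'\in\Sk(H')$. Then
\[
w(y')\big(B_0\,\xi_{i_1}B_1\cdots\xi_{i_l}B_l\,v(y)\big)=O(\epsilon^l).
\]
\end{lemma}

\begin{proof}
We use induction on $l$. The case $l=0$ follows from (T2).

Suppose that $x_{i_1}$ satisfies the first alternative in \eqref{eq: two kinds}. We move $\xi_{i_1}$ to the right end of the product. By \eqref{eq: commutation}, a commutator with some $B_j$ gives $\epsilon$ times an expression with $l-1$ factors $\xi$. A commutator with another $\xi_j$ gives $\epsilon^2$ times an expression with $l-2$ such factors. At the right end we have $x_{i_1}y=hy_1$ for some $y_1\in\Sk(H)$, so that $\xi_{i_1}v(y)=O(\epsilon^3)\,v(y_1)$, and $l-1$ factors remain. By induction, every term is $O(\epsilon^l)$.

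If $x_{i_1}$ satisfies the second alternative, we move $\xi_{i_1}$ to the left and argue in the same way with $y'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: gaps}}

Suppose that the conclusion fails for an infinite set of levels. In the rest of the proof $k$ runs through this set. Put $\eta=m-4\theta>0$.

The operator $\Ad U$ is unitary for the Hilbert--Schmidt norm $\|\cdot\|_{HS}$ on $\End(V_k)$. By assumption, each of its eigenvalues is either equal to $1$ or at distance at least $k^{-\theta}$ from $1$. Hence, for every operator $A$ and every $s\geq1$,
\[
\|\Delta A\|\leq\|\Delta A\|_{HS}\leq k^{\theta(s-1)}\|\Delta^sA\|_{HS}\leq k^{\theta s}(\dim V_k)^{1/2}\,\|\Delta^sA\| .
\]
Fix $s$ and let $L=s(m+1)$. By (R1) and Lemma \ref{lemma: differences},
\[
\|\Delta(R^Lu)\|=O(\epsilon^{\eta s-2d})\qquad\text{for every } u\in\Sk .
\]
In particular this holds for $u=1$. Since $R^L\Delta(u)=\Delta(R^Lu)-\Delta(R^L)\,\phi(u)$, the same bound holds for $R^L\Delta(u)$.

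Let $a,y,y'$ be as in Proposition \ref{prop: pairing}, and put $b=\Delta a$. For $u\in\Sk$ we have $ub=\Delta(ua)-\Delta(u)\,\phi(a)$. Therefore
\begin{equation}\label{eq: small}
\|R^L\,u\,b\|=O(\epsilon^{\eta s-2d})\qquad\text{for every } u\in\Sk .
\end{equation}

We now insert $1=R^L(1+\epsilon^{-2}N)^L$ into the pairing and obtain
\[
w(y')\big(b\,v(y)\big)=\sum_{i=0}^L\binom Li\,\epsilon^{-2i}\;w(y')\big(R^LN^ib\,v(y)\big).
\]
By \eqref{eq: small} and (T2), the terms with $i\leq\eta s/4$ are $O(\epsilon^{\eta s/2-2d})$. For the other terms, observe that $\epsilon^{-2i}N^i$ is a sum of words of length $2i$ in $\xi_1,\dots,\xi_p$. By Lemma \ref{lemma: localization}, such a term is $O(\epsilon^{2i})$, and hence $O(\epsilon^{\eta s/2})$. Altogether
\[
w(y')\big(b\,v(y)\big)=O(\epsilon^{\eta s/2-2d}).
\]
The left-hand side does not depend on $s$, and $s$ is arbitrary. So it decays faster than every power of $1/k$.

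By (T1) and (T3), the left-hand side equals $\kappa_k\,\langle y',by\rangle(t_k)$. The rational function $\langle y',by\rangle$ is non-zero by Proposition \ref{prop: pairing}, so it vanishes to some finite order $r$ at $t=1$. Thus
\[
\big|w(y')\big(b\,v(y)\big)\big|\geq c\,k^{-r-g\dim G/2}
\]
for some $c>0$ and all large $k$. This contradiction proves the theorem. \qed

\begin{remark}
The bound on the level in Theorem \ref{thm: main} must depend on $\phi$. Indeed, for fixed $k$, suitable powers of two intersecting separating Dehn twists generate a non-abelian free subgroup of $\I\cap\ker\rho_k$, and this subgroup meets every $\I_j$ non-trivially.
\end{remark}

\begin{thebibliography}{BHMV}

\bibitem[An92]{HHA} H.~H. Andersen, \emph{Tensor products of quantized tilting modules}, Comm. Math. Phys. \textbf{149} (1992), 149--159.

\bibitem[An06]{And06} J.~E. Andersen, \emph{Asymptotic faithfulness of the quantum $SU(n)$ representations of the mapping class groups}, Ann. of Math. \textbf{163} (2006), 347--368.

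\bibitem[An12]{And12} J.~E. Andersen, \emph{Hitchin's connection, Toeplitz operators, and symmetry invariant deformation quantization}, Quantum Topol. \textbf{3} (2012), 293--325.

\bibitem[AMU]{AMU} J.~E. Andersen, G.~Masbaum and K.~Ueno, \emph{Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc. \textbf{141} (2006), 477--488.

\bibitem[AMS]{AMS} J.~E. Andersen, P.~Masulli and F.~Sch\"atz, \emph{Formal connections for families of star products}, Comm. Math. Phys. \textbf{342} (2016), 739--768.

\bibitem[AU]{AU} J.~E. Andersen and K.~Ueno, \emph{Construction of the Witten--Reshetikhin--Turaev TQFT from conformal field theory}, Invent. Math. \textbf{201} (2015), 519--559.

\bibitem[ADW]{ADW} S.~Axelrod, S.~Della Pietra and E.~Witten, \emph{Geometric quantization of Chern--Simons gauge theory}, J. Differential Geom. \textbf{33} (1991), 787--902.

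\bibitem[BK]{BK} B.~Bakalov and A.~Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, University Lecture Series 21, Amer. Math. Soc., 2001.

\bibitem[BDKY]{BDKY} G.~Belletti, R.~Detcherry, E.~Kalfagianni and T.~Yang, \emph{Growth of quantum $6j$-symbols and applications to the volume conjecture}, J. Differential Geom. \textbf{120} (2022), 199--229.

\bibitem[BHMV]{BHMV} C.~Blanchet, N.~Habegger, G.~Masbaum and P.~Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995), 883--927.

\bibitem[BFK]{BFK} D.~Bullock, C.~Frohman and J.~Kania-Bartoszy\'nska, \emph{Topological interpretations of lattice gauge field theory}, Comm. Math. Phys. \textbf{198} (1998), 47--81.

\bibitem[De]{Det} R.~Detcherry, \emph{The Andersen--Masbaum--Ueno conjecture for the derived subgroup of the Johnson kernel}, arXiv:2603.29397 (2026).

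\bibitem[DK]{DK} R.~Detcherry and E.~Kalfagianni, \emph{Quantum representations and monodromies of fibered links}, Adv. Math. \textbf{351} (2019), 676--701.

\bibitem[EJ]{EJ} J.~K. Egsgaard and S.~F. J\o rgensen, \emph{The homological content of the Jones representations at $q=-1$}, J. Knot Theory Ramifications \textbf{25} (2016); arXiv:1402.6059.

\bibitem[FWW]{FWW} M.~H. Freedman, K.~Walker and Z.~Wang, \emph{Quantum $SU(2)$ faithfully detects mapping class groups modulo center}, Geom. Topol. \textbf{6} (2002), 523--539.

\bibitem[Hi]{Hit} N.~J. Hitchin, \emph{Flat connections and geometric quantization}, Comm. Math. Phys. \textbf{131} (1990), 347--380.

\bibitem[Iv]{Iva} N.~V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Translations of Mathematical Monographs 115, Amer. Math. Soc., 1992.

\bibitem[Ki]{Kir} A.~Kirillov, Jr., \emph{On an inner product in modular tensor categories}, J. Amer. Math. Soc. \textbf{9} (1996), 1135--1169.

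\bibitem[La]{Las} Y.~Laszlo, \emph{Hitchin's and WZW connections are the same}, J. Differential Geom. \textbf{49} (1998), 547--576.

\bibitem[MN]{MN} J.~March\'e and M.~Narimannejad, \emph{Some asymptotics of topological quantum field theory via skein theory}, Duke Math. J. \textbf{141} (2008), 573--587.

\bibitem[MS]{MS} J.~March\'e and R.~Santharoubane, \emph{Asymptotics of quantum representations of surface groups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 1275--1296.

\bibitem[Ma]{Mas} H.~Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 99--116.

\bibitem[Mc]{McC} J.~McCarthy, \emph{A ``Tits-alternative'' for subgroups of surface mapping class groups}, Trans. Amer. Math. Soc. \textbf{291} (1985), 583--612.

\bibitem[RT]{RT} N.~Reshetikhin and V.~G. Turaev, \emph{Invariants of $3$-manifolds via link polynomials and quantum groups}, Invent. Math. \textbf{103} (1991), 547--597.

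\bibitem[Sa]{San} R.~Santharoubane, \emph{Limits of the quantum $SO(3)$ representations for the one-holed torus}, J. Knot Theory Ramifications \textbf{21} (2012); arXiv:1202.1813.

\bibitem[Sh]{Shu} M.~A. Shubin, \emph{Pseudodifferential operators and spectral theory}, 2nd ed., Springer, 2001.

\bibitem[Ts]{Tsu} S.~Tsuji, \emph{The Torelli group and the Kauffman bracket skein module}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018), 163--178.

\bibitem[Tu]{Tur} V.~G. Turaev, \emph{Quantum invariants of knots and $3$-manifolds}, de Gruyter Studies in Mathematics 18, de Gruyter, 1994.

\bibitem[We]{Wen} H.~Wenzl, \emph{$C^*$ tensor categories from quantum groups}, J. Amer. Math. Soc. \textbf{11} (1998), 261--282.

\bibitem[Wi]{Wit} E.~Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. \textbf{121} (1989), 351--399.

\end{thebibliography}

\end{document}
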